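# Alperin's weight conjecture from covers of an elliptic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the blockwise Alperin weight conjecture for every finite group and every prime. More precisely, every automorphism stabilizing a block fixes as many irreducible Brauer characters as classes of weights. The proof does not use the classification of finite simple groups. It rests on a $p$-adic divisibility theorem for Galois covers of a punctured elliptic curve. Combined with published results, it gives the Alperin–McKay conjecture and Brauer's $k(B)$-conjecture for all blocks with abelian defect groups. It also shows that a block has exactly three ordinary irreducible characters if and only if its defect groups have order 3.

## 1. Introduction

Let $B$ be a $p$-block of a finite group $G$, and put $k(B)=|\mathrm{Irr}(B)|$ and $l(B)=|\mathrm{IBr}(B)|$. Rizo, Schaeffer Fry and Vallejo [RSV] determined the defect groups of principal blocks with $k(B)=5$, and presented this as evidence for the Alperin–McKay conjecture. The question behind such classifications is whether the numbers of characters in a block are determined $p$-locally. Alperin's weight conjecture [Al] gives a local formula for $l(B)$, and hence, through Brauer's subsection formula, for $k(B)$.

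A *weight* of $G$ is a pair $(Q,\varphi)$, where $Q$ is a $p$-subgroup and $\varphi\in\mathrm{Irr}(N_G(Q)/Q)$ has defect zero. It is a *$B$-weight* if the block of $N_G(Q)$ containing $\varphi$ induces to $B$. Let $\mathrm{Alp}(B)$ be the set of $G$-classes of $B$-weights.

**Theorem A.** *Let $B$ be a $p$-block of a finite group $G$, and let $x\in\mathrm{Aut}(G)$ stabilize $B$. Then*
$$|\mathrm{IBr}(B)^x|=|\mathrm{Alp}(B)^x|.$$
*In particular, $l(B)=|\mathrm{Alp}(B)|$.*

Thus $\mathrm{Aut}(G)_B$ has the same permutation character on the two sets, and there is an equivariant bijection whenever $\mathrm{Out}(G)_B$ is cyclic.

The main step is the following theorem. We write $[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}$.

**Theorem B.** *Let $H=N\langle x\rangle$ be a finite group with $N\trianglelefteq H$ and $O_p(N)=1$. Let $z:N\to\overline{\mathbb Z}_p$ be invariant under $H$-conjugation and zero on $p$-regular elements. Put*
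$$S_n^*(H)=\sum z(g_1)\cdots z(g_n),$$
*summed over the tuples $(\alpha,\beta,g_1,\dots,g_n)$ that generate $H$ and satisfy*
$$\alpha,g_i\in N,\qquad \beta\in xN,\qquad [\alpha,\beta]g_1\cdots g_n=1.$$
*Then, for $a\ge1$,*
$$v_p\big(S^*_{p^a}(H)\big)\ge a-\log_p\big(|H|(a+1)\big).$$

For example, take $H=N=A_5$ and $p=5$, with $z$ the indicator function of the elements of order 5. Then $S_n^*(H)=60\,(24^n+(-6)^n-2(-1)^n)$, which tends to $0$ in $\mathbb Z_5$ along $n=5^a$.

**Corollary C.** *Let $B$ have defect group $D$ and Brauer correspondent $b$ in $N_G(D)$.*

1. *If $D$ is abelian, then $l(B)=l(b)$ and $k(B)=k(b)\le|D|$, and the Alperin–McKay conjecture holds for $B$.*
2. *Some finite group has a block $B^*$ with normal defect group isomorphic to $Z(D)$ and with $k(B^*)\le k(B)$.*
3. *$k(B)=3$ if and only if $|D|=3$.*
4. *If $k(B)\le5$, then $|Z(D)|\le7$. For abelian $D$, $k(B)=4$ implies $|D|\in\{4,5\}$, and $k(B)=5$ implies $|D|\in\{5,7\}$.*

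Theorems A and B are independent of the classification. Some results quoted for Corollary C depend on it. We do not prove the Alperin–McKay conjecture for nonabelian defect groups, or Navarro's Galois refinement of the weight conjecture.

### Previous results

The weight conjecture was known for many families. These include $p$-solvable groups (Okuyama; see [IN]), symmetric groups [AF], and groups of Lie type in defining characteristic [Ca]. Navarro–Tiep [NT] and Späth [Sp] reduced it to inductive conditions on simple groups. The blockwise condition has been verified for type A [FLZ] and recently for types B and C [BC], among other cases.

The Alperin–McKay conjecture is known for $p=2$ [Ru]. Statement (3) is the conjecture of Külshammer, Navarro, Sambale and Tiep. For arbitrary blocks, the classifications for $k(B)=3,4,5$ were conditional on the Alperin–McKay conjecture [KNST, MRS4, MRS5]. The recent preprint [P21] announces solutions of Brauer's Problem 21 and the Héthelyi–Külshammer conjecture. These give lower bounds for $k(B)$, whereas Theorem A gives an exact local formula.

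### Sources of the ideas

The passage between weights and alternating sums is due to Knörr and Robinson [KR], and the cancellation of chains to Quillen [Qu]. We prove the equivariant versions we need. Section 2 adapts the Dwork–Robba and Christol–Dwork decomposition of differential modules by spectral radius; see [Ke]. The exceptional set constructed there is motivated by the tails in Raynaud's work on reduction of covers [Ra].

I also have an imprecise recollection of a 2026 announcement, attributed to OpenAI, of a proof of the numerical conjecture by counting commutator tuples and studying covers of curves. I cannot confirm it or give a reference, and no proof below relies on it. That recollection suggested the general strategy. If it is accurate, credit for the strategy and priority for the case $x=1$ of Theorem A belong to that work.

## 2. A small exceptional set attached to a cover

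Let $\mathcal O$ be a complete discrete valuation ring of characteristic $0$, with uniformizer $\pi$ and residue field $k=\overline{\mathbb F}_p$. Let $E$ be an elliptic curve over $\mathcal O$, with nowhere vanishing invariant differential $\omega$.

Let $R$ be the local ring of a smooth $\mathcal O$-scheme at a generic point of its special fibre. It is a discrete valuation ring with uniformizer $\pi$. Write $L$ for its fraction field and $\ell$ for its residue field. Put
$$X=E\times_{\mathcal O}\operatorname{Spec}R.$$
This is a regular two-dimensional scheme, proper over $R$. A bar denotes reduction modulo $\pi$.

Let $t_1,\dots,t_n\in E(R)$ have distinct reductions, and let $T\subset X$ be the union of their graphs. An *$H$-cover* is a Galois cover of smooth projective curves with an identification of its group with $H$.

**Proposition 2.1.** *Suppose that the forms $t_i^*\omega$ span a subspace of dimension at least $n-\gamma$ in $\Omega_{\ell/k}$. Let $Y\to X_L$ be a geometrically connected $H$-cover, unramified outside $T$, with some ramification index divisible by $p$. If $O_p(H)=1$, there is a finite closed subset $\Sigma\subset\bar X$ such that:*

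*(a) the number $r$ of geometric points of $\Sigma$ satisfies $1\le r\le |H|(\gamma+1)$;*

*(b) $\Sigma$ is preserved by every $\mathcal O$-automorphism of $X$ that preserves $T$ and lifts, on the generic fibre, to $Y$.*

The bound in (a) is independent of $n$. To obtain it we differentiate along the base $R$ as well as along the curve.

*Proof.* We may replace $\mathcal O$ by a finite extension. This preserves the hypotheses, does not change $\bar X$, and the automorphisms in (b) extend.

Let $F\subset F'$ be the function fields of $X$ and $Y$, and put $d=|H|$. Let $\eta$ be the generic point of $\bar X$, let $V=\mathcal O_{X,\eta}$, and let $v$ be its valuation, with $v(p)=1$. A *lattice* is a finitely generated $V$-submodule of $F'$ that spans $F'$ over $F$.

Put $\mathcal E=\Omega_{X/\mathcal O}(\log T)$. Its dual $\mathcal D$ is the sheaf of $\mathcal O$-derivations preserving the ideal of $T$. Each local section $\partial$ of $\mathcal D$ extends uniquely to $F'$, and the extension commutes with $H$. It also preserves regular functions on $Y$. Indeed, étale locally on $X_L$, the cover is either trivial or obtained by adjoining $h^{1/e}$ for a local equation $h$ of $T$, and
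$$\partial(h^{1/e})=\frac{\partial h}{eh}\,h^{1/e}.$$

**Step 1: a stable vector bundle.** Choose a commuting $V$-basis $(\partial_j)$ of $\mathcal D_\eta$, dual to étale coordinates. For each $j$ and each $f$ in a fixed $F$-basis of $F'$, take the first linear relation
$$\partial_j^{\,\mu}f=\sum_{i=1}^{\mu}b_i\,\partial_j^{\,\mu-i}f,\qquad b_i\in F. \tag{2.1}$$
Let $s$ be the maximum of $0$ and all the numbers $-v(b_i)/i$ arising from these relations. After enlarging $\mathcal O$, choose $c\in\mathcal O$ with $v(c)=s$.

The module
$$M_{f,j}=\bigoplus_{i<\mu}V(c\partial_j)^if$$
is stable under $c\partial_j$. Summing over $f$ gives a lattice stable under $c\partial_j$. Any two lattices are commensurable, and the finitely many operators $c\partial_j$ commute with each other and with $\pi$. So the images of a given lattice under all monomials in these operators lie in a single lattice.

Hence there is a smallest lattice $\Lambda$ that is stable under $c\mathcal D_\eta$ and contains the integral closure of $V$ in $F'$.

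Define a sheaf $\mathcal L$ on $X$ as follows. Its sections over $U$ are the elements of $F'$ that are regular above $U_L$ and, if $\eta\in U$, belong to $\Lambda$. This sheaf is coherent and reflexive. It is therefore locally free of rank $d$, because $X$ is regular of dimension two. It is stable under $c\mathcal D$.

**Step 2: $s>0$.** Suppose that $c$ is a unit. Choose $t_i$ whose ramification index $e$ is divisible by $p$. Near its reduction, let $h$ be an equation of $t_i$, and let $\partial$ be the $R$-linear derivation with $\partial h=h$. It induces an $R$-linear endomorphism of the finite free $R$-module $\mathcal L|_{t_i}$.

After inverting $p$, this module is the coordinate ring of the fibre of $Y$ above $t_i$. For a point $y$ of that fibre, $\partial$ acts on the subquotient $\mathfrak m_y/\mathfrak m_y^2$ by $1/e$. So $1/e$ is integral over $R$, a contradiction.

**Step 3: definition of $\Sigma$.** Since $\pi\mid c$, each $c\partial$ induces an $\mathcal O_{\bar X}$-linear endomorphism $\theta(\partial)$ of $\bar{\mathcal L}$. It depends linearly on $\partial$. These endomorphisms commute, because
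$$[c\partial,c\partial']=c\cdot c[\partial,\partial'].$$
Taking the characteristic polynomial with $\partial$ as a variable gives
$$\det(\lambda-\theta(\partial))=\lambda^d+\sum_{i=1}^d a_i(\partial)\lambda^{d-i},\qquad a_i\in H^0(\bar X,\operatorname{Sym}^i\bar{\mathcal E}).$$

Not all the $a_i$ vanish. To see this, choose a relation (2.1) at which $s$ is attained. Then $c\partial_j$ acts on $M_{f,j}/\pi M_{f,j}$ by a companion matrix that is not nilpotent. So its powers do not tend to zero on $M_{f,j}$, and it cannot be nilpotent on $\Lambda/\pi\Lambda$.

Let $m\ge1$ be the largest index with $a_m\neq0$. Define $\Sigma$ to be the zero set of the section $a_m$. The automorphisms in (b) fix $c$ and preserve $\mathcal D$, $\Lambda$ and $\mathcal L$. So they preserve $\Sigma$, which proves (b).

**Step 4: the upper bound.** The reduction of $\Omega_{X/\mathcal O}$ is the trivial bundle with fibre $W=\ell\omega\oplus\Omega_{\ell/k}$. By invariance of $\omega$, the conormal bundle of the graph of $t_i$ is generated by the constant form $\omega_i=\omega-t_i^*\omega$. Therefore
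$$\bar{\mathcal E}=W\otimes\mathcal O_{\bar X}+\sum_i\mathcal O_{\bar X}(\bar t_i)\,\bar\omega_i$$
inside $W\otimes\ell(\bar X)$.

Choose a set $J$ of at least $n-\gamma$ indices for which the $\bar\omega_i$ are independent, and extend these vectors to a basis of $W$. With $T'=\sum_{i\notin J}\bar t_i$, we get
$$\bar{\mathcal E}\subset\bigoplus_{i\in J}\mathcal O_{\bar X}(\bar t_i+T')\ \oplus\ \mathcal O_{\bar X}(T')^{\oplus(\dim W-|J|)}.$$
So $\operatorname{Sym}^m\bar{\mathcal E}$ embeds in a direct sum of line bundles of degree at most $m(\gamma+1)$. Some component of $a_m$ is nonzero, and that component vanishes on $\Sigma$. Thus $r\le d(\gamma+1)$.

It remains to show that $\Sigma\ne\varnothing$. We assume $\Sigma=\varnothing$ and construct a nontrivial normal $p$-subgroup of $H$.

**Step 5: splitting $\mathcal L$ modulo every power of $\pi$.** The residue fields of $\bar X$ are infinite. So each point of $\bar X$ has an affine neighbourhood $U\subset X$ and a section $\partial\in\mathcal D(U)$ for which $a_m(\partial)$ is a unit on $\bar U$. Put $\delta=c\partial$ and $M_q=\mathcal L(U)/\pi^q\mathcal L(U)$.

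The characteristic polynomial of $\delta$ on $M_1$ is $\lambda^{d-m}$ times a polynomial with unit constant term. Hence
$$M_1=M_1^0\oplus M_1^1,$$
where the summands have ranks $d-m$ and $m$, and $\delta$ is nilpotent on the first and bijective on the second.

At the geometric generic point, the joint eigenvalues of $\theta$ are $d$ linear forms on $\bar{\mathcal D}$. Exactly $m$ of them are nonzero, and none of these $m$ vanishes on $\partial$. Consequently
$$\text{every }\theta(\partial')\text{ is nilpotent on }M_1^0. \tag{2.2}$$

For a $\mathbb Z[\delta]$-module $M$, consider the condition that $M\to M[\delta^{-1}]$ is surjective, with kernel killed by a power of $\delta$. It is equivalent to having a Fitting decomposition
$$M=\ker\delta^j\oplus\operatorname{im}\delta^j\qquad(j\gg0),$$
and it passes to extensions by the snake lemma. Since $M_q$ is filtered by copies of $M_1$, it has such a decomposition $M_q^0\oplus M_q^1$.

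Let $\Psi$ be multiplication by a function on $U$, or an operator $c\partial'$. Each commutator with $\delta$ gains a factor $c$, so $(\operatorname{ad}\delta)^q\Psi=0$ on $M_q$. The identities
$$\delta^j\Psi=\sum_{i<q}\binom ji\big((\operatorname{ad}\delta)^i\Psi\big)\delta^{j-i},\qquad
\Psi\delta^j=\sum_{i<q}(-1)^i\binom ji\delta^{j-i}\big((\operatorname{ad}\delta)^i\Psi\big)$$
for large $j$ show that $\Psi$ preserves both summands. In particular, the summands are $\mathcal O_X(U)$-submodules.

The decomposition is independent of $\partial$. Indeed, suppose that $a_m(\partial')$ is also a unit. By (2.2), $c\partial'$ is nilpotent on $M_1^0$, and its determinant on $M_1^1$ is $\pm a_m(\partial')$. Filtering by powers of $\pi$, we see that it is nilpotent on $M_q^0$ and bijective on $M_q^1$. So it has the same Fitting decomposition.

The projections onto $M_q^0$ therefore glue, compatibly in $q$. By the theorem on formal functions they define an idempotent
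$$\epsilon\in\varprojlim_q\operatorname{End}(\mathcal L/\pi^q\mathcal L)=\operatorname{End}(\mathcal L)\otimes_R\widehat R$$
of rank $d-m$.

**Step 6: the normal subgroup.** Let $\widehat F$ be the completion of $F$ at $v$, and let $\widetilde F=\widehat L(E)\subset\widehat F$. Put
$$\widetilde F'=F'\otimes_F\widetilde F,\qquad \widehat F'=F'\otimes_F\widehat F.$$
By geometric connectedness, $\widetilde F'/\widetilde F$ is a Galois field extension with group $H$. The idempotent $\epsilon$ acts $\widetilde F$-linearly on $\widetilde F'$. By Step 5, its image on $\widehat F'$ is
$$\mathcal A=\{f\in\widehat F':(c\partial)^jf\to0\text{ as }j\to\infty,\text{ for every }\partial\in\mathcal D_\eta\}.$$

This set contains $1$ and is $H$-stable. It is closed under multiplication by the Leibniz rule. So $\epsilon\widetilde F'=\mathcal A\cap\widetilde F'$ is an $H$-stable intermediate field of degree $d-m<d$. It is the fixed field of a normal subgroup $Z\neq1$ of $H$. Since it spans $\mathcal A$ over $\widehat F$, the group $Z$ fixes $\mathcal A$ pointwise.

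Write $\widehat F'=\prod_{w\mid v}F'_w$. In one factor, let $F_w^{\rm t}$ be the maximal tamely ramified subextension of $F'_w/\widehat F$. It is obtained from an unramified extension by adjoining $(u\pi)^{1/e}$, with $u$ a unit and $p\nmid e$. Every $\partial\in\mathcal D_\eta$ therefore preserves its valuation ring. As $v(c)>0$, we get $F_w^{\rm t}\subset\mathcal A$, where we extend by zero in the other factors.

Thus $Z$ stabilizes the factor $F'_w$ and fixes $F_w^{\rm t}$. So $Z$ lies in the wild inertia group at $w$, which is a $p$-group. This contradicts $O_p(H)=1$. ∎

## 3. Proof of Theorem B

Put $n=p^a$. We interpret the tuples as covers and find a group acting on these covers whose orbit lengths are all divisible by a large power of $p$.

### 3.1. The Galois action

Lift an ordinary elliptic curve over $k$ to an elliptic curve $E$ over a finite extension $\mathcal O$ of the Witt ring $W(k)$. Enlarge $\mathcal O$ so that:

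- the $|H|$-th roots of unity and the $|H|$-torsion points of $E$ are rational;
- there is a point $\varepsilon\in E(\mathcal O)$ of order $n$ whose reduction $\bar\varepsilon$ also has order $n$.

Let $K$ be the function field of $E^n$, and let $t_i\in E(K)$, for $i\in\mathbb Z/n$, be the projections. Define an automorphism $\rho$ of $E^n$, of order $n$, by
$$(\rho t)_i=t_{i-1}+\varepsilon.$$
It fixes the point $t^0=(i\bar\varepsilon)_i$ of $\bar E^n$.

We regard Galois groups as acting on spectra. An element $g\in\operatorname{Gal}(K^{\rm alg}/K^\rho)$ induces $\rho^{j(g)}$ on $\operatorname{Spec}K$, where $j$ is a homomorphism to $\mathbb Z/n$. Let it act on $E\times\operatorname{Spec}K^{\rm alg}$ by
$$\tilde g=(\text{translation by }j(g)\varepsilon)\times g. \tag{3.1}$$
This sends the graph of $t_i$ to that of $t_{i+j(g)}$. It therefore permutes the finitely many isomorphism classes of connected $H$-covers of $E_{K^{\rm alg}}$ that are unramified outside the $t_i$.

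By the Riemann existence theorem, these classes correspond to the $H$-conjugacy classes of generating tuples with $[\alpha,\beta]g_1\cdots g_n=1$. The element $g_i$ is the local monodromy at $t_i$. Each class consists of $|H:Z(H)|$ tuples.

The action (3.1) fixes the $|H|$-th roots of unity, so it permutes the local monodromy classes cyclically. It thus preserves the conditions $g_i\in N$ and the product $\prod z(g_i)$.

When all $g_i$ lie in $N$, the conditions $\alpha\in N$ and $\beta\in xN$ specify the isomorphism class of the induced unramified $H/N$-cover of $E$. This class is also preserved, because translations act trivially on the geometric fundamental group of $E$, and the $|H|$-torsion is rational.

Choose a finite Galois extension $\mathbf L/K^\rho$, containing $K$, through which the action factors. Let $w$ be an extension to $\mathbf L$ of the valuation of $K$ defined by the special fibre $\bar E^n$.

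We use Epp's theorem [Ep] in the following form: if a discrete valuation ring dominates $\mathcal O$ and has residue field finitely generated over $k$, then its ramification index becomes 1 after a suitable finite extension of $\mathcal O$ and normalization. Extending constants, we may therefore assume that $\pi$ is a uniformizer for $w$.

Let $\mathbf l$ be the residue field of $w$. Let $\Delta\le\operatorname{Gal}(\mathbf L/K^\rho)$ be the decomposition group of $w$, and let $I$ be its inertia group over $K$. Then:

- $j:\Delta\to\mathbb Z/n$ is surjective, since $\rho$ preserves the valuation of $K$;
- $\mathbf l/k(\bar E^n)$ is normal, and $\Delta\cap\ker j$ maps onto its automorphism group;
- $I\trianglelefteq\Delta$, and $|I|$ is the inseparable degree of $\mathbf l/k(\bar E^n)$.

It suffices to show that the $\Delta$-orbit of every cover contributing a nonzero term has length $M$ satisfying
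$$v_p(M)\ge a-\log_p\big(|H|(a+1)\big). \tag{3.2}$$

### 3.2. Applying Proposition 2.1

Fix such a cover $Y$. Its local monodromies are $p$-singular elements of $N$. They remain $p$-singular in $H/O_p(H)$, because $O_p(H)\cap N=1$.

If a finite group has trivial $O_p$, then its centre is a $p'$-group, and the quotient by the centre again has trivial $O_p$. Repeatedly factoring out the centre, we obtain a quotient of $H$ with trivial centre and trivial $O_p$, in which the local monodromies remain $p$-singular. Passing to the quotient cover is $\Delta$-equivariant, so it replaces $M$ by a divisor. In proving (3.2), we may thus assume
$$Z(H)=O_p(H)=1.$$

Let $L\subset\mathbf L$ be the fixed field of the stabilizer of $Y$ in $\operatorname{Gal}(\mathbf L/K)$. As an $H$-cover, $Y$ has no nontrivial automorphisms, so it descends uniquely to $L$.

Let $R$ be the valuation ring of $w|_L$, with residue field $\ell$. It is essentially of finite type over $\mathcal O$ and has uniformizer $\pi$. Since $k$ is perfect, $R$ is a local ring of a smooth $\mathcal O$-scheme, as required in Section 2.

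The inseparable degree of $\ell/k(\bar E^n)$ is $|I:I_Y|$, say $p^\gamma$. Since $I\trianglelefteq\Delta$,
$$\gamma\le v_p(M). \tag{3.3}$$
The space $\Omega_{\ell/k}$ has dimension $n$. Its quotient by the span of the $t_i^*\omega$ is $\Omega_{\ell/k(\bar E^n)}$, which has dimension at most $\gamma$. Proposition 2.1 now gives a set $\Sigma\subset\bar E_\ell$ with $r$ geometric points, where
$$1\le r\le|H|(\gamma+1). \tag{3.4}$$

Each $g\in\Delta_Y$ preserves $L$ and $R$. By uniqueness of descent, $\tilde g$ lifts to the model of $Y$ over $L$. So $\tilde g$ preserves $\Sigma$.

### 3.3. Summing the exceptional points

Let $\xi\in\bar E(\mathbf l^{\rm perf})$ be the sum of the $r$ geometric points of $\Sigma$, where $\mathbf l^{\rm perf}$ is the perfect closure. Define an action of $\Delta$ on $\bar E(\mathbf l^{\rm perf})$ by
$$g\star\xi'=\xi'\circ g^{-1}+r\,j(g)\bar\varepsilon.$$
Invariance of $\Sigma$ shows that $\Delta_Y$ fixes $\xi$. Put $\zeta=\sum_{g\in\Delta/\Delta_Y}g\star\xi$. This sum has $M$ terms, so
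$$\zeta\circ g=\zeta+Mr\,j(g)\bar\varepsilon\qquad(g\in\Delta).$$

In particular, $\zeta$ is fixed by $\Delta\cap\ker j$, and is therefore defined over $k(\bar E^n)^{\rm perf}$. Composing with a sufficiently high Frobenius isogeny $\Phi:\bar E\to\bar E'$, we obtain a rational map $\zeta':\bar E^n\dashrightarrow\bar E'$ with
$$\zeta'\circ\rho=\zeta'+Mr\,\Phi(\bar\varepsilon).$$

A rational map from a smooth variety to an abelian variety is a morphism. We may thus evaluate at the fixed point $t^0$ of $\rho$, which gives $Mr\,\Phi(\bar\varepsilon)=0$. Frobenius is injective on points, so
$$p^a\mid Mr.$$

With $b=v_p(M)$, (3.3) and (3.4) give $p^a\le p^b|H|(b+1)$. This implies (3.2) if $b\le a$, and (3.2) is immediate if $b>a$. ∎

## 4. Proof of Theorem A

Characters take values in $\overline{\mathbb Q}_p$. We write $\omega_\psi$ for the central character of $\psi$, $\lambda_B$ for the central character of $B$ in characteristic $p$, and $e_B$ for the block idempotent. Standard block theory is taken from [Na]. Put $A=G\rtimes\langle x\rangle$.

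Let $\mathcal N$ be the set of chains of $p$-subgroups of $G$
$$\sigma=(1=P_0<P_1<\dots<P_m)$$
in which every $P_i$ is normal in $P_m$, and put $|\sigma|=m$. The stabilizer $G_\sigma$ satisfies
$$P_mC_G(P_m)\le G_\sigma\le N_G(P_m).$$
So every block of $G_\sigma$ induces to $G$. Let $B_\sigma$ be the sum of those inducing to $B$. Its idempotent in characteristic $p$ is $\mathrm{Br}_{P_m}(e_B)$ [Na, Theorem 4.14].

Define $\mathsf K_x(B)$ to be the sum of $(-1)^{|\sigma|}$ over the $x$-fixed $G$-orbits of pairs $(\sigma,\psi)$ with $\psi\in\mathrm{Irr}(B_\sigma)$. Define $\mathsf L_x(B)$ in the same way using $\mathrm{IBr}(B_\sigma)$.

### 4.1. Three lemmas

For $H\le A$, put $\nu(H)=\sum_{\sigma\in\mathcal N^H}(-1)^{|\sigma|}$.

**Lemma 4.1.** *If $O_p(H\cap G)\ne1$, then $\nu(H)=0$.*

*Proof.* Suppose that $Q\ne1$ is a $p$-subgroup whose product with each term of a chain is a subgroup. Let $i$ be the largest index with $Q\not\le P_i$. Delete $QP_i$ if it is the next term, and insert it otherwise. This operation is an involution that reverses parity.

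Apply it with $Q$ the Frattini subgroup of $P$ to the $H$-fixed chains with a given last term $P$ that is not elementary abelian. It preserves the last term, and preserves membership in $\mathcal N$. Chains with elementary abelian last term always belong to $\mathcal N$. So $\nu(H)$ equals the alternating count of all $H$-fixed chains of $p$-subgroups starting at 1. The involution with $Q=O_p(H\cap G)$ shows that this count is zero. ∎

**Lemma 4.2.** *Let $y\in A$ normalize $M\le G$, and let $z=\sum z(g)g$ be central in $\overline{\mathbb Q}_pM$. Then*
$$\sum_{\substack{\alpha,g_i\in M,\ \beta\in yM\\ [\alpha,\beta]g_1\cdots g_n=1}}z(g_1)\cdots z(g_n)=|M|\sum_{\psi\in\mathrm{Irr}(M)^y}\omega_\psi(z)^n.$$

*Proof.* Put $C=\sum_{\alpha\in M,\,\beta\in yM}[\alpha,\beta]$. The left side is the coefficient of 1 in $Cz^n$, namely
$$|M|^{-1}\sum_\psi\psi(1)\psi(C)\omega_\psi(z)^n.$$
The central element $\sum_\beta\beta\alpha^{-1}\beta^{-1}$ acts in $\psi$ by the scalar $|M|\psi(y\alpha^{-1}y^{-1})/\psi(1)$. By orthogonality, $\psi(C)$ equals $|M|^2/\psi(1)$ if $y$ fixes $\psi$, and is zero otherwise. ∎

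**Lemma 4.3.** *If $B$ has positive defect, there is an $A$-invariant $z\in Z(\overline{\mathbb Z}_pG)$, supported on $p$-singular elements, with $\lambda_B(z)=1$ and $\lambda_{B'}(z)=0$ for all $B'\ne B$.*

*Proof.* Let $x_p$ and $x_{p'}$ be the $p$-part and $p'$-part of $x$. Let $\hat B$ be the block of $\hat G=G\langle x_p\rangle$ covering $B$, with defect group $\hat D$. Then $\hat D\cap G$ is a defect group of $B$. So we can choose $1\ne u\in Z(\hat D)\cap G$.

Choose a defect class of $\hat B$, with representative $g$ such that $\hat D\in\mathrm{Syl}_p(C_{\hat G}(g))$. The element $g$ is $p$-regular, so it lies in $G$. Let $\chi\in\mathrm{Irr}(\hat B)$ have height zero. Since $\lambda_{\hat B}$ is nonzero on the defect class, $\chi(g)$ is a unit. Hence so is $\chi(ug)$, which is congruent to it modulo the maximal ideal.

The group $\hat D$ is also Sylow in $C_{\hat G}(ug)$. So if $C$ is the $\hat G$-class sum of $ug$, then $\omega_\chi(C)$ is a unit. This class lies in $G$, and therefore $\lambda_B(C)=\lambda_{\hat B}(C)\ne0$.

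Take $z$ to be a suitable unit multiple of
$$e_B\sum_{t\in\langle x_{p'}\rangle}C^t.$$
It is $A$-invariant and has the required central characters. It is supported on $p$-singular elements by block orthogonality [Na, Corollary 3.7]. ∎

### 4.2. The alternating sums

**Proposition 4.4.** *If $B$ has positive defect, then $\mathsf K_x(B)=0$.*

*Proof.* Take $z$ from Lemma 4.3, and let $z_\sigma$ be its part supported on $G_\sigma$. By the definition of block induction, $\omega_\psi(z_\sigma)$ reduces to 1 for $\psi\in\mathrm{Irr}(B_\sigma)$, and to 0 for all other $\psi\in\mathrm{Irr}(G_\sigma)$. Its $p^a$-th powers therefore converge to 1 or 0, respectively.

Let $S_n(\sigma)$ be the sum of $\prod z(g_i)$ over the solutions of $[\alpha,\beta]g_1\cdots g_n=1$ with $\alpha,g_i\in G_\sigma$ and $\beta\in xG\cap A_\sigma$. The last set is empty unless the $G$-orbit of $\sigma$ is $x$-fixed, and then it is a coset of $G_\sigma$. Lemma 4.2 gives
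$$\lim_{a\to\infty}\sum_{\sigma\in\mathcal N}(-1)^{|\sigma|}S_{p^a}(\sigma)=|G|\,\mathsf K_x(B).$$

Now group the tuples by the subgroup $H\le A$ that they generate:
$$\sum_{\sigma\in\mathcal N}(-1)^{|\sigma|}S_n(\sigma)=\sum_{H\le A,\ HG=A}\nu(H)S_n^*(H).$$
Here $S_n^*(H)$ is formed with $N=H\cap G$ and the coset $H\cap xG$. If $O_p(N)\ne1$, then $\nu(H)=0$ by Lemma 4.1. Otherwise $S^*_{p^a}(H)\to0$ by Theorem B. So the limit is zero. ∎

**Proposition 4.5.** *$\mathsf K_x(B)=\mathsf L_x(B)$.*

*Proof.* A class function $f$ on $G_\sigma$ corresponds to the family of functions $g\mapsto f(ug)$ on the $p$-regular elements of $C_{G_\sigma}(u)$, where $u$ ranges over the $p$-elements of $G_\sigma$. This is a linear isomorphism onto the conjugation-invariant families. It commutes with automorphisms, and it respects blocks by Brauer's second main theorem.

For each chain length, it identifies the permutation module on the $G$-orbits of pairs $(\sigma,\psi)$ with that on the $G$-orbits of triples $(\sigma,u,\varphi)$. In these triples, $\varphi\in\mathrm{IBr}(C_{G_\sigma}(u))$ lies in a block inducing to $B$. The triples with $u=1$ contribute $\mathsf L_x(B)$.

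The number of $x$-fixed $G$-orbits on a finite $A$-set is the average, over $y\in xG$, of the number of $y$-fixed points. So fix $y\in xG$ and a $p$-element $1\ne u\in G$ commuting with $y$. We must show that the alternating count of $y$-fixed triples with this $u$ is zero.

Lemma 4.1 gives $\nu(H)=0$ whenever $\langle u,y\rangle\le H\le C_A(u)$. By downward induction on $H$, the alternating count of the chains whose stabilizer in $C_A(u)$ is exactly $H$ is also zero. The number of permitted $y$-fixed characters $\varphi$ depends only on this stabilizer. The claim follows. ∎

If $B$ has defect zero, only the trivial chain contributes. We have thus proved, for every finite group, every automorphism $x$ and every $x$-stable block,
$$\mathsf L_x(B)=\begin{cases}1&\text{if }B\text{ has defect zero},\\0&\text{otherwise.}\end{cases} \tag{4.1}$$

### 4.3. From chains to weights

The trivial chain contributes $|\mathrm{IBr}(B)^x|$ to $\mathsf L_x(B)$. Group the other chains by the $G$-class of $Q=P_1$. Only $x$-fixed classes contribute. For such a class, choose $y\in xG$ normalizing $Q$, and put $\bar N=N_G(Q)/Q$.

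The chains with $P_1=Q$ correspond to the normal chains $\bar\sigma$ of $\bar N$, and
$$|\bar\sigma|=|\sigma|-1,\qquad \mathrm{IBr}(G_\sigma)=\mathrm{IBr}(\bar N_{\bar\sigma}).$$
Let $\bar e\in Z(k\bar N)$ be the image of $\mathrm{Br}_Q(e_B)$, and let $P$ be the last term of $\sigma$. The image of $\mathrm{Br}_P(e_B)$ in $k\bar N$ is $\mathrm{Br}_{P/Q}(\bar e)$. Indeed, on each $P$-stable coset of $Q$, the nontrivial $P$-orbits contribute zero to the sum of the coefficients.

So a Brauer character belongs to $B_\sigma$ exactly when its block in $\bar N_{\bar\sigma}$ induces to a block occurring in $\bar e$. The class of $Q$ therefore contributes
$$-\sum_{\bar b}\mathsf L_y(\bar b),$$
summed over the $y$-stable blocks $\bar b$ of $\bar N$ occurring in $\bar e$. By (4.1), this is minus the number of $y$-fixed defect-zero characters in $\bar e$. These characters correspond exactly to the $x$-fixed classes of $B$-weights whose subgroup is conjugate to $Q$.

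Finally, the right side of (4.1) counts the $B$-weights with $Q=1$. Rearranging gives $|\mathrm{IBr}(B)^x|=|\mathrm{Alp}(B)^x|$. ∎

## 5. Proof of Corollary C

Let $(D,e)$ be a maximal $B$-subpair, and put $U=N_G(D,e)$. The quotient $U/DC_G(D)$ is a $p'$-group. Let $\vartheta$ be the canonical character of $e$, a defect-zero character of $DC_G(D)/D$.

For $u\in Z(D)$, let $B_u$ be the block of $C_G(u)$ determined by $(D,e)$. It has defect group $D$. Let $b_u$ be its Brauer correspondent. As $u$ runs over representatives of the $U$-orbits on $Z(D)$, the pairs $(u,B_u)$ and $(u,b_u)$ represent the major subsections of $B$ and $b$, respectively; see [AB].

The number of $B_u$-weights with subgroup $D$ is
$$l(b_u)=|\mathrm{Irr}(C_U(u)/D\mid\vartheta)|.$$
Brauer's subsection formula and Theorem A give
$$k(B)\ \ge\sum_{u\in Z(D)/U}l(B_u)\ \ge\sum_{u\in Z(D)/U}l(b_u). \tag{5.1}$$

**(1)** The subgroup $Q$ of a weight satisfies $C_{D'}(Q)\le Q\le D'$ for some defect group $D'$ of its block. If $D$ is abelian, every weight subgroup is therefore a defect group. So $l(B_u)=l(b_u)$ for all $u$, including $u=1$. All subsections are major, and hence $k(B)=k(b)$. This deduction from the weight conjecture is Alperin's [Al].

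By Kessar and Malle [KM], every irreducible character in a block with abelian defect groups has height zero. Thus $k_0(B)=k_0(b)$, which is the Alperin–McKay conjecture for $B$.

By Reynolds [Re], $k(b)$ is the number of characters in a block of a $p$-solvable group with defect group isomorphic to $D$. Brauer's inequality holds for such blocks by the solution of the $k(GV)$-problem [GMRS]. So $k(B)\le|D|$.

**(2)** Form $G^*=Z(D)\rtimes(U/D)$. Its normal subgroup $Z(D)\times DC_G(D)/D$ has index prime to $p$. Therefore $\mathrm{Irr}(G^*\mid\vartheta)$ is a union of blocks with normal defect group $Z(D)$.

The action of $U$ on $Z(D)$ factors through a $p'$-group. Each subgroup of $U$ thus fixes equally many elements of $Z(D)$ and of $\mathrm{Irr}(Z(D))$, so these $U$-sets are isomorphic. Clifford theory gives
$$|\mathrm{Irr}(G^*\mid\vartheta)|=\sum_{u\in Z(D)/U}|\mathrm{Irr}(C_U(u)/D\mid\vartheta)|.$$
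This is at most $k(B)$ by (5.1). Take $B^*$ to be any of these blocks.

**(3) and (4)** We use the following known implications for a block satisfying the Alperin–McKay conjecture [Br, KNST, MRS4, MRS5].

| Number of irreducible characters | Defect group |
|---|---|
| 1, 2, 3 | order 1, 2, 3, respectively |
| 4 | order 4 or 5 |
| 5 | $C_5$, $C_7$, $D_8$ or $Q_8$ |

They apply to $B^*$, since its defect group is normal. By (1), they also apply to $B$ when $D$ is abelian. This proves (4).

Suppose $k(B)=3$. Then $|D|>2$, and (2) gives $|Z(D)|\in\{2,3\}$. Landrock [La, Corollaries 1.3 and 1.6] proved that $4\mid k_0(B)$ when $p=2$ and $|D|\ge4$, and that $3\mid k_0(B)$ when $p=3$ and $D\neq1$. Hence $p=3$ and $k_0(B)=k(B)$. By Brauer's height zero theorem [MNST], $D$ is abelian, so $|D|=|Z(D)|=3$. The converse follows from Brauer's theory of blocks of defect one. ∎
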